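\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}

\begin{document}

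\title[Eigenfunctions on locally symmetric spaces]{Control and equidistribution of eigenfunctions\\ on locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact locally symmetric space of noncompact type and arbitrary rank, we prove that Laplace eigenfunctions and the Schr\"odinger equation are controlled from any open set meeting all fast horocycles. For two families of arithmetic manifolds of higher rank, this applies to every nonempty open set. Without using Hecke operators, we also show that nondegenerate quantum limits on compact irreducible quotients of $(\mathbb H^2)^n$ dominate $1-2^{-n}$ times the volume, and we prove a similar bound for $\SL_n(\R)$. The constant given by entropy bounds is $1/2$. Following Dyatlov--J\'ez\'equel, Athreya--Dyatlov--Miller and Cunningham, we apply an uncertainty principle only along the most expanded directions. In higher rank these depend on the direction of propagation, and we use many directions of propagation at once.
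\end{abstract}

\maketitle

\section{Introduction}

A basic question in quantum chaos is how little mass a high-frequency eigenfunction can have on a fixed open set. We study it on a compact locally symmetric space $M=\Gamma\backslash G/K$. Here $G$ is a connected semisimple Lie group with finite center and no compact factors, $K$ is a maximal compact subgroup, and $\Gamma$ is a torsion-free cocompact lattice. We normalize the measure $\vol$ on $M$ to have mass one.

Dyatlov--Jin \cite{DJ} proved a frequency-independent lower bound on hyperbolic surfaces. When $M$ has rank at least two, its geodesic flow is neither Anosov nor ergodic. The expansion rates vary with the direction of the geodesic, and some of them vanish on the walls of the Weyl chamber. Our first result extends \cite{DJ} to this setting.

Let $\fa$ be a Cartan subspace of the Lie algebra $\fg$ of $G$. Call $E\in\fg\setminus0$ \emph{fast} if, for some $H\in\fa\setminus0$, it is an eigenvector of $\ad H$ for the largest eigenvalue. A \emph{fast horocycle} is a curve $\{\Gamma g\exp(sE)K:s\in\R\}$ with $g\in G$ and $E$ fast.

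\begin{thm}\label{t:control}
Let $\Omega\subset M$ be an open set which meets every fast horocycle. Then there is $C$ such that for all $\lambda\geq2$ and $u\in H^2(M)$,
\begin{equation}\label{e:main}
\|u\|_{L^2(M)}\leq C\|u\|_{L^2(\Omega)}+C\frac{\log\lambda}{\lambda}\|(\Delta+\lambda^2)u\|_{L^2(M)}.
\end{equation}
Moreover, for every $t_0>0$ there is $C'$ such that for all $u\in L^2(M)$,
\begin{equation}\label{e:obs}
\|u\|^2_{L^2(M)}\leq C'\int_0^{t_0}\|e^{it\Delta}u\|^2_{L^2(\Omega)}\,dt.
\end{equation}
\end{thm}

We have two families of higher rank in mind.
\begin{enumerate}[(A)]
\item $G=\SL_2(\R)^n$ with $n\geq2$, and $\Gamma$ is irreducible.
\item $G=\SL_n(\R)$ with $n\geq3$ prime, and $\Gamma$ is commensurable with the norm one units of an order in a central division algebra of degree $n$ over $\Q$.
\end{enumerate}

\begin{cor*}
Suppose that $\Gamma$ is of type {\rm(B)}, or that it is of type {\rm(A)} and comes from a quaternion algebra over a totally real field which is not a base change from a proper subfield. Then \eqref{e:main} and \eqref{e:obs} hold for every nonempty open $\Omega\subset M$.
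\end{cor*}

Our second result concerns joint eigenfunctions $u_j$ of the $G$-invariant differential operators. They have spectral parameters $\lambda_j\in\fa_{\mathbb C}$ with bounded imaginary part. As in \cite{SV07}, the sequence is called \emph{nondegenerate} if $|\lambda_j|\to\infty$ and no limit point of $\lambda_j/|\lambda_j|$ lies on a wall.

\begin{thm}\label{t:que}
Put $N=2^n$ in case {\rm(A)} and $N=\binom{n}{\lfloor n/2\rfloor}$ in case {\rm(B)}. For every nondegenerate sequence of $L^2$-normalized joint eigenfunctions and every continuous $\phi\geq0$ on $M$,
\[
\liminf_{j\to\infty}\int_M\phi\,|u_j|^2\,d\vol\geq\Big(1-\frac1N\Big)\int_M\phi\,d\vol.
\]
\end{thm}

The quantum unique ergodicity conjecture \cite{RS}, in its higher rank form \cite{SV07}, predicts this inequality with the constant $1$. Theorem~\ref{t:que} proves it up to a defect which is exponentially small in the rank.

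We now describe earlier work. For hyperbolic surfaces, \eqref{e:main} is due to \cite{DJ} and \eqref{e:obs} to Jin \cite{Jin}. Both rest on the Fractal Uncertainty Principle (FUP) of Bourgain--Dyatlov \cite{BD}, and both were extended to Anosov surfaces in \cite{DJN}. The closest predecessors of Theorem~\ref{t:control} are the results of Athreya--Dyatlov--Miller \cite{ADM} on complex hyperbolic manifolds and of Kim--Miller \cite{KM} on real hyperbolic manifolds. The latter use Cohen's higher dimensional FUP \cite{Co}, as we do. We know of no earlier estimate of this kind for irreducible spaces of higher rank.

If the $u_j$ are also Hecke eigenfunctions, equidistribution results are due to Lindenstrauss \cite{Li} and Silberman--Venkatesh \cite{SV07}, \cite{SV19}. Brooks--Lindenstrauss \cite{BL} dispense with Hecke operators on quotients of $\mathbb H^2\times\mathbb H^2$ when one partial eigenvalue stays bounded, which is a degenerate case. For nondegenerate sequences, Anantharaman--Silberman \cite{AS} combined an entropy bound with measure rigidity. In the setting of Theorem~\ref{t:que} their method gives the constant $1/2$. We use measure rigidity as they do, but replace the entropy bound by an almost orthogonality argument. Its case $N=2$ is close to the argument of Faure--Nonnenmacher \cite{FN} for cat maps.

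Our starting point is the idea used by Cunningham \cite{Cu} to obtain spectral gaps on complex hyperbolic manifolds, which goes back to \cite{ADM} and to Dyatlov--J\'ez\'equel \cite{DJe}. One propagates until the fastest directions feel the uncertainty principle, and treats the slower directions as parameters. With $h$ the inverse frequency, we stop when the fastest directions have expanded by $h^{-1/2}$. The propagated observable is then a function of commuting operators in a fixed representation of a Heisenberg group (Proposition~\ref{p:key}). Propagating forward and backward gives a position and a momentum, and Theorem~\ref{t:control} follows from the FUP on a bounded range of scales. A joint eigenfunction can be propagated in every direction of $\fa$. We find $N$ directions, any two of which see a pair of conjugate variables, and this gives Theorem~\ref{t:que}.

We work on $\Gamma\backslash G$, where the walls cause no singularity, and we need no anisotropic calculus. Our lifts are a variant of those in \cite{SV07}, \cite{NV}. The auxiliary Heisenberg variables are modelled on Faure's treatment of prequantum maps \cite{Fa}.

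Two questions remain open. We do not prove quantum unique ergodicity. We also do not know whether \eqref{e:main} holds for all nonempty open sets on an irreducible space of higher rank which has non-dense fast horocycles.

\section{Locally symmetric spaces}\label{s:geometry}

\subsection{Notation and invariant operators.}
Let $\fg=\fk\oplus\fp$ be the Cartan decomposition, with involution $\theta$ and $\fa\subset\fp$. The metric on $M$ comes from an invariant form $B$ on $\fg$ which is a positive multiple of the Killing form on each simple ideal. We put $|X|^2=-B(X,\theta X)$ and $A=\exp\fa$. Write
\[
\fg=\fg_0\oplus\bigoplus_{\alpha\in\Sigma}\fg_\alpha
\]
for the restricted root decomposition. Fix an orthonormal basis $(X_i)$ of $\fg$ with $X_i\in\fg_{\alpha_i}$, where $\alpha_i\in\Sigma\cup\{0\}$. For $V\in\fa$ let $\beta(V)=\max_{\alpha\in\Sigma}\alpha(V)$. Then $\beta(-V)=\beta(V)>0$ for $V\neq0$.

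Let $Z=\Gamma\backslash G$, with invariant probability measure $dx$. Functions on $M$ are viewed as $K$-invariant functions on $Z$. The group acts unitarily by $\pi(g)v(x)=v(xg)$, and $X\in\fg$ acts by the corresponding vector field. Thus
\begin{equation}\label{e:Ad}
X\pi(g)=\pi(g)\,\Ad(g^{-1})X.
\end{equation}

For a polynomial $p$ on $\fg$ we define $\Op_h(p)$ linearly, sending the monomial $B(\cdot,Y_1)\cdots B(\cdot,Y_m)$ to the symmetrized product of the operators $\frac hiY_j$. If $p$ is real and $\Ad(G)$-invariant, then $\Op_h(p)$ is symmetric and lies in the center $\mathcal Z$ of the enveloping algebra. For $p(\xi)=B(\xi,\xi)$ we get $-h^2\mathcal C$, where the Casimir operator $\mathcal C$ agrees with $\Delta$ on $K$-invariant functions.

\subsection{Dynamics along the fast directions.}
A \emph{fast pair} $(a,\fu)$ consists of an element $a=\exp V$, where $V\in\fa$ and $\beta(V)=1$, and a nonzero subspace $\fu\subset\bigoplus_{\alpha(V)=1}\fg_{-\alpha}$. The space $\fu$ is abelian, since no root takes the value $-2$ at $V$, and its nonzero elements are fast. We have
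\begin{equation}\label{e:dilate}
x\exp(q)a^j=xa^j\exp(e^jq),\qquad x\in Z,\quad q\in\fu,\quad j\in\mathbb Z.
\end{equation}
We use this identity to produce two kinds of small subsets of $\fu$.

\begin{defi}
Let $S$ be a subset of a Euclidean space.
\begin{enumerate}[i)]
\item $S$ is $\nu$-porous on lines from scales $r_0$ to $r_1$ if every segment of length $r\in[r_0,r_1]$ contains the center of a ball of radius $\nu r$ disjoint from $S$.
\item $S$ is $(L,C)$-thin if its intersection with any ball of radius $L$ can be covered by $CL^{1/2}$ balls of radius $1/L$.
\end{enumerate}
\end{defi}

A fixed invertible linear map preserves both properties, up to constant factors in $\nu,r_0,r_1$ and $C$. The intersection of a thin set with an affine subspace is thin.

\begin{lem}\label{l:porous}
Let $\Omega$ be as in Theorem~\ref{t:control}. There exist $\phi\in C_c^\infty(\Omega;[0,1])$ and $\nu,s_0>0$ with the following property. Let $(a,\fu)$ be a fast pair, let $\ell\in\mathbb N$, and put $\Psi(x)=\sum_{|j|\leq\ell}\phi(xa^j)$. Then for every $x\in Z$ the set
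\[
\{q\in\fu:\Psi(x\exp q)\leq1/2\}
\]
is $\nu$-porous on lines from scales $2s_0e^{-\ell}$ to $2s_0e^{\ell}$.
\end{lem}

\begin{proof}
We begin with a compactness argument, as in \cite[Lemma 2.4]{Cu}. The set $\mathcal E$ of fast unit vectors is compact. Exhaust $\Omega$ by increasing open sets $\Omega_m\Subset\Omega$. The sets
\[
\{(x,E)\in Z\times\mathcal E:\ x\exp(sE)K\in\Omega_m\text{ for some }|s|<m\}
\]
form an increasing open cover of $Z\times\mathcal E$, so one of them is the whole space. Call its index $s_0$. Choose $\phi=1$ near $\overline{\Omega_{s_0}}$, and $\rho>0$ such that $\phi(y\exp Y)=1$ whenever $yK\in\Omega_{s_0}$ and $|Y|\leq\rho$.

Given a segment in $\fu$ whose length $r$ is in the stated range, choose $|j|\leq\ell$ with $2s_0\leq e^jr\leq2es_0$. By \eqref{e:dilate}, the segment contains a point $q$ with $x\exp(q)a^jK\in\Omega_{s_0}$. Then $\phi(x\exp(q')a^j)=1$ for all $q'\in\fu$ with $|q'-q|\leq e^{-j}\rho$. So $\nu=\rho/(2es_0)$ works.
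\end{proof}

\begin{lem}\label{l:thin}
Let $(a,\fu)$ be a fast pair and let $\mu_0$ be a finite $a$-invariant measure on $Z$ of zero entropy. There is $C$ such that the following holds for every $\varepsilon>0$ and all large $\ell$. There exists $\Psi\in C^\infty(Z;[0,1])$ with $\int\Psi\,d\mu_0\geq\mu_0(Z)-\varepsilon$ such that
\[
\{q\in\fu:\Psi(x\exp q)>0\}
\]
is $(e^\ell,C)$-thin for every $x\in Z$.
\end{lem}

\begin{proof}
Fix a Riemannian distance $d$ on $Z$. By compactness there are $r\in(0,1)$ and $\delta>0$ such that $d(y,y\exp q)>\delta$ whenever $y\in Z$, $q\in\fu$ and $r\leq|q|\leq er$.

Take a finite partition of $Z$ into sets of diameter less than $\delta/2$. Its refinement by the maps $a^j$, $|j|\leq\ell$, has entropy $o(\ell)$. By Markov's inequality, for large $\ell$ all but $\varepsilon/2$ of the mass lies in at most $e^{\ell/2}$ atoms. Each of these lies in an open set $O_m$ such that $d(ya^j,y'a^j)<\delta$ for all $y,y'\in O_m$ and $|j|\leq\ell$. By inner regularity we can choose $\Psi$, supported in $\bigcup_mO_m$, with the required integral.

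Suppose that $x\exp q$ and $x\exp q'$ lie in the same $O_m$. By \eqref{e:dilate}, we have $e^j|q-q'|\notin[r,er]$ for $|j|\leq\ell$. Hence $|q-q'|\notin[re^{-\ell},re^{\ell+1}]$. Within a ball of radius $re^\ell$, each $O_m$ therefore contributes a set of diameter at most $e^{-\ell}$. A ball of radius $e^\ell$ is covered by boundedly many such balls.
\end{proof}

\subsection{Rigidity in the two families.}
We use the following known classification.

\begin{prop}[\cite{Li}, \cite{EKL}]\label{p:rigid}
In cases {\rm(A)} and {\rm(B)}, an ergodic $A$-invariant probability measure on $Z$ either equals $dx$ or has zero entropy for every element of $A$.
\end{prop}

In case (B) this is the theorem of Einsiedler--Katok--Lindenstrauss for lattices of inner type, in the form used in \cite{SV19} and \cite{AS}. In case (A) it follows from \cite[Theorem 1.1]{Li}. Indeed, entropy is subadditive on $A$ \cite{Hu}, so a measure of positive entropy has positive entropy for the diagonal group of one factor. By $A$-ergodicity, so do almost all of its ergodic components for that group. The rest of $A$ provides recurrence under the other factors. By \cite{Li} the measure is then a combination of algebraic measures invariant under the chosen factor. All orbits of that factor are dense because $\Gamma$ is irreducible, so the measure is $dx$.

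The Corollary follows from Theorem~\ref{t:control} and the next lemma, since fast vectors are nilpotent.

\begin{lem}
For $\Gamma$ as in the Corollary, every orbit in $Z$ of a nontrivial one-parameter unipotent subgroup $U$ is dense.
\end{lem}

\begin{proof}
Let $\mathsf D$ be the division algebra and $\mathbf G$ its norm one group, viewed as a $\Q$-group. In case (A), $\mathbf G(\R)$ may have compact factors; we lift the orbit and prove density upstairs. By the theorems of Ratner \cite{Ra} and Shah \cite[Section 3]{Sh}, the closure of $\Gamma gU$ is $\Gamma\mathbf L(\R)^\circ g$, where $\mathbf L$ is the smallest $\Q$-subgroup containing $gUg^{-1}$. Since $\mathsf D$ has no nonzero nilpotent elements, $\mathbf L$ is reductive. It is connected and is not a torus. We must show that $\mathbf L=\mathbf G$.

In case (B), a maximal $\Q$-torus of $\mathbf L$ lies in the norm one torus $\mathbf T$ of a field of degree $n$. The Galois group contains an $n$-cycle, which acts irreducibly on the rational character space of $\mathbf T$ because $n$ is prime. Thus $\mathbf T\subset\mathbf L$. The roots of $\mathbf L$ define a partition of $\{1,\ldots,n\}$ which is stable under the $n$-cycle and has a block of size at least two. This partition has only one block.

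In case (A), let $\mathsf F$ be the center of $\mathsf D$, and let $\mathsf D^0$ be the Lie algebra of elements of trace zero. Take a simple ideal $\fl\subset\mathsf D^0$ of the rational Lie algebra of $\mathbf L$, with centroid $\mathsf F_0$. The $\mathsf F$-span of $\fl$ is not solvable, so it equals $\mathsf D^0$. Hence $\mathsf D^0$ is a simple factor of $\fl\otimes_\Q\mathsf F$. It follows that $\mathsf D^0=\fl\otimes_{\mathsf F_0}\mathsf F$ for some embedding $\mathsf F_0\subset\mathsf F$. Then $\mathsf D$ is a base change from $\mathsf F_0$, so $\mathsf F_0=\mathsf F$ and $\fl=\mathsf D^0$.
\end{proof}

Such quaternion algebras exist over every totally real field. Take two rational primes which split completely, and let $\mathsf D$ ramify at exactly one place above each and nowhere else.

\section{Coherent lifts and fine microlocal estimates}\label{s:micro}

\subsection{Coherent lifts.}
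Fix an integer $J\geq2$. For $H\in\fp$ and $X\in\fg$ define the symmetric operator
\[
D_X=D_X^H:=h^{-1/2}\Big(\frac hiX-B(H,X)\Big).
\]
For a smooth function $w$ on $Z$ with values in a Hilbert space, put
\[
\|w\|_H^2:=\sum_{m=0}^J\ \sum_{i_1,\ldots,i_m}\|D_{X_{i_1}}\cdots D_{X_{i_m}}w\|^2,
\]
where unmarked norms are $L^2$ norms. A bound on $\|w\|_H$ says that $w$ has frequency $H/h+O(h^{-1/2})$.

\begin{lem}\label{l:lift}
Let $\phi\in C^\infty(M)$ be nonnegative. There is $C$ such that the following holds for all small $h$ and all $\delta>0$. Suppose $\|u\|=1$ and $u$ is a sum of eigenfunctions of $-h^2\Delta$ with eigenvalues at most $4$. Then there exist $H\in\fa$ and $\psi\in C_c^\infty(G)$ such that $v=\int_G\psi(g)\pi(g)u\,dg$ has norm one and
\begin{equation}\label{e:lift}
\int\phi|v|^2+\delta\big(|H|^2+\|v\|_H^2\big)\leq\int\phi|u|^2+C\sqrt h+C\delta.
\end{equation}
\end{lem}

\begin{proof}
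1. The elliptic operator $\sum X_i^2$ agrees with $\Delta$ on $K$-invariant functions. Hence
\begin{equation}\label{e:ell}
\|(hX_{i_1})\cdots(hX_{i_m})u\|\leq C_m.
\end{equation}
For $b\in C_c^\infty(\fg)$ and $\xi\in\fg$ put
\[
v_\xi[b](x):=(2\pi\sqrt h)^{-\dim\fg/2}\int_\fg b(Y)e^{-iB(\xi,Y)/\sqrt h}\,u(xe^{\sqrt hY})\,dY.
\]
Plancherel's theorem gives
\begin{equation}\label{e:planch}
\int_\fg|v_\xi[b](x)|^2\,d\xi=\int_\fg|b(Y)|^2|u(xe^{\sqrt hY})|^2\,dY.
\end{equation}
Applying it also after differentiating by $\sqrt h\,\partial_Y$, and using \eqref{e:ell}, we get
\begin{equation}\label{e:moments}
\int_\fg(1+|\xi|)^{2m}\|v_\xi[b]\|^2\,d\xi\leq C_m,
\end{equation}
uniformly for $b$ in a bounded subset of $C_c^\infty(\fg)$.

2. Write the right invariant vector fields of $G$ in exponential coordinates. For $X\in\fg$ acting in the variable $x$, this gives
\[
\sqrt h\,X\big[u(xe^{\sqrt hY})\big]=\big(X+\sqrt h\,r(Y)\big)\cdot\nabla_Y\big[u(xe^{\sqrt hY})\big],
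\]
where $r$ and its derivatives are locally bounded uniformly in $h$. Integrating by parts,
\[
h^{-1/2}\Big(\frac hiX-B(\xi,X)\Big)v_\xi[b]=v_\xi\Big[B(\xi,r)b+i\operatorname{div}\big((X+\sqrt h\,r)b\big)\Big].
\]
If $X\in\fk$, then $Xu=0$. Using left invariant vector fields, we see that some $(X+\sqrt h\,r'(Y))\cdot\nabla_Y$ annihilates $u(xe^{\sqrt hY})$. The same integration by parts shows that $h^{-1/2}B(\xi,X)v_\xi[b]$ has the same form as the right side above.

Write $\xi=\xi_\fk+\xi_\fp$. The two identities together give, for every $X\in\fg$,
\[
D_X^{\xi_\fp}v_\xi[b]=v_\xi[b_0]+\sum_i\xi_i\,v_\xi[b_i].
\]
Here $\xi_i$ are the coordinates of $\xi$, and $b_0,b_i$ are independent of $\xi$ and bounded in $C_c^\infty(\fg)$.

3. Fix $b$ of $L^2$ norm one and put $v_\xi=v_\xi[b]$. Iterating the last formula and using \eqref{e:moments}, we obtain
\[
\int_\fg\big(|\xi|^2\|v_\xi\|^2+\|v_\xi\|^2_{\xi_\fp}\big)\,d\xi\leq C.
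\]
By \eqref{e:planch},
\[
\int_\fg\|v_\xi\|^2\,d\xi=1,\qquad\int_\fg\int_Z\phi|v_\xi|^2\,dx\,d\xi=\int\phi|u|^2+O(\sqrt h).
\]
Thus for some $\xi$ with $v_\xi\neq0$, the function $v_\xi/\|v_\xi\|$ satisfies \eqref{e:lift} with $\xi_\fp$ in place of $H$. Choose $k\in K$ with $H:=\Ad(k)\xi_\fp\in\fa$, and put $v=\pi(k)v_\xi/\|v_\xi\|$. By \eqref{e:Ad} this does not change the left side of \eqref{e:lift}, since $\phi$ is $K$-invariant and $\Ad(k)$ is orthogonal.
\end{proof}

For the rest of this section, $h$ runs through a sequence tending to zero, and we pass to subsequences freely. We assume given the following $h$-dependent data:
\begin{itemize}
\item a space $\cV\subset C^\infty(Z)$ which is the common kernel of a subset of $\mathcal Z$;
\item elements $H\in\fa$ converging to some $H_0\neq0$;
\item unit vectors $v\in\cV$ with $\|v\|_H=O(1)$, such that $|v|^2dx$ converges weakly to a probability measure $\mu$.
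\end{itemize}
A family $w$ of Hilbert space valued functions is \emph{coherent} if its scalar components lie in $\cV$ and $\|w\|_H=O(1)$.

For bounded $Y\in\fg$ and $X'=e^{-\sqrt h\ad Y}X$, equation \eqref{e:Ad} gives
\[
D_X\pi(e^{\sqrt hY})=\pi(e^{\sqrt hY})\big(D_{X'}+h^{-1/2}B(H,X'-X)\big).
\]
So $\pi(e^{\sqrt hY})$ preserves coherence. If we put
\[
\omega(X,Y):=B(H_0,[X,Y]),
\]
then, uniformly for bounded $Y$,
\begin{equation}\label{e:shift}
D_X\pi(e^{\sqrt hY})w=\pi(e^{\sqrt hY})\big(D_X+\omega(X,Y)\big)w+o(\|w\|_H)\quad\text{in }L^2.
\end{equation}

\subsection{A substitute for Egorov's theorem.}

\begin{defi}\label{d:adm}
A family $V\in\fa$ converging to some $V_0\neq0$ is admissible if there are real $\Ad(G)$-invariant polynomials $p=p_h$, of degree at most $J$ and with bounded coefficients, and real numbers $\tau=\tau_h$, such that $dp(H)=B(V,\cdot)$ and
\[
\|(\Op_h(p)-\tau)w\|\leq o\Big(\frac{h}{\log(1/h)}\Big)\|w\|\quad\text{uniformly for }w\in\cV.
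\]
\end{defi}

\begin{lem}\label{l:comm}
Let $V$ be admissible and let $w$ be coherent with $\|w\|\leq1$. Then, uniformly for $f\in C^\infty(Z)$,
\begin{equation}\label{e:comm}
\Big|\int(Vf)|w|^2\Big|\leq C\sqrt h\sum_{\alpha_i+\alpha_j=0}\|X_if\|_\infty\|D_{X_j}w\|+o\Big(\frac{\|f\|_\infty}{\log(1/h)}\Big).
\end{equation}
The constant $C$ does not depend on the family $w$.
\end{lem}

\begin{proof}
Since $\Op_h(p)$ is symmetric, admissibility gives
\[
\langle[\Op_h(p),f]w,w\rangle=o\big(h\|f\|_\infty/\log(1/h)\big).
\]
Substitute $\frac hiX=B(H,X)+\sqrt hD_X$. Taylor's formula at $H$ gives the exact identity
\[
\Op_h(p)=p(H)+\sqrt h\,D_V+h\sum_{i,j}c_{ij}D_{X_i}D_{X_j}+h^{3/2}\mathcal R.
\]
Here $(c_{ij})$ is a bounded symmetric matrix, and $\mathcal R$ is a symmetric operator which is a polynomial of degree at most $J$ in the $D_{X_i}$ with bounded coefficients. The group $\Ad(A)$ preserves $p$ and fixes $H$, so it preserves the Hessian of $p$ at $H$. Therefore $c_{ij}=0$ unless $\alpha_i+\alpha_j=0$.

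We have $[D_X,f]=-i\sqrt h\,Xf$. Thus the linear term contributes $-ih\int(Vf)|w|^2$. Since the $D_X$ are symmetric,
\[
|\langle[D_{X_i}D_{X_j},f]w,w\rangle|\leq\sqrt h\big(\|X_jf\|_\infty\|D_{X_i}w\|+\|X_if\|_\infty\|D_{X_j}w\|\big).
\]
Finally, $|\langle[\mathcal R,f]w,w\rangle|\leq2\|f\|_\infty\|\mathcal Rw\|=O(\|f\|_\infty)$. Dividing by $h$ gives \eqref{e:comm}.
\end{proof}

Taking $w=v$ and $f$ independent of $h$, we find that
\begin{equation}\label{e:inv}
\mu\text{ is invariant under }\exp(\R V_0)\text{ for every admissible }V.
\end{equation}

For admissible $V$, define the propagation time $T$ by $e^{T\beta(V)}=h^{-1/2}$. Along a subsequence the limits
\[
c_\alpha:=\lim_{h\to0}\sqrt h\,e^{T\alpha(V)}\in[0,1],\qquad\alpha\in\Sigma\cup\{0\},
\]
exist, and at least one of them equals $1$. We call $\alpha$ \emph{fast for $V$} if $c_\alpha>0$, and put
\[
\fu_V:=\bigoplus_{\alpha\text{ fast}}\fg_{-\alpha},\qquad\bar\fu_V:=\bigoplus_{\alpha\text{ fast}}\fg_{\alpha}=\fu_{-V}.
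\]
Let $c_V$ be the automorphism of $\fu_V$ which is multiplication by $c_\alpha$ on $\fg_{-\alpha}$. A fast root satisfies $\alpha(V_0)=\beta(V_0)$, so $(\exp(V_0/\beta(V_0)),\fu_V)$ is a fast pair.

The next lemma says that up to time $T$, only the fast roots can obstruct the invariance of $|w|^2dx$.

\begin{lem}\label{l:egorov}
Let $V,w$ be as in Lemma~\ref{l:comm} and fix $\Psi\in C^\infty(Z)$. Then
\[
\Big|\int\Psi(xe^{TV})|w|^2\,dx-\int\Psi|w|^2\,dx\Big|\leq C_\Psi\sum_{X_j\in\bar\fu_V}\|D_{X_j}w\|+o(1),
\]
with $C_\Psi$ independent of the family $w$.
\end{lem}

\begin{proof}
Put $f_t(x)=\Psi(xe^{tV})$. Then $Vf_t=\partial_tf_t$, and $\|X_if_t\|_\infty\leq C_\Psi e^{t\alpha_j(V)}$ when $\alpha_i+\alpha_j=0$. Integrate \eqref{e:comm} over $0\leq t\leq T=O(\log(1/h))$. The coefficient of $\|D_{X_j}w\|$ is at most $C_\Psi I_j$, where
\[
I_j=\sqrt h\int_0^Te^{t\alpha_j(V)}\,dt.
\]
If $\alpha_j(V_0)\leq0$, then $I_j\leq Th^{1/4}$ for small $h$. Otherwise $I_j\leq C\sqrt h\,e^{T\alpha_j(V)}$. So $I_j$ is bounded, and it tends to zero unless $\alpha_j$ is fast.
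\end{proof}

\subsection{Fine microlocalization at the scale $h^{1/2}$.}\label{s:fine}
For $w=v$ the error in Lemma~\ref{l:egorov} is of order one. We remove it by adding auxiliary variables.

Let $\fv=\bigoplus_{\alpha(H_0)\neq0}\fg_\alpha$. For $X\in\fg_\alpha$ we have $\omega(X,Y)=\alpha(H_0)B(X,Y)$. So $\omega$ is a symplectic form on $\fv$ which pairs $\fg_\alpha$ only with $\fg_{-\alpha}$. On $\cK=L^2(\fv,dY)$ consider the self-adjoint operators
\begin{equation}\label{e:ccr}
P_X:=\frac1i\partial_X+\frac12\omega(X,Y),\qquad[P_X,P_{X'}]=i\omega(X,X'),\qquad X,X'\in\fv.
\end{equation}
They generate a unitary representation of the Heisenberg group which is independent of $h$. By the Stone--von Neumann theorem, it is a multiple of the Schr\"odinger representation.

Fix $\chi\in C_c^\infty(\fv)$ of $L^2$ norm one. For $R\geq1$ let $\chi_R(Y)=R^{-\dim\fv/2}\chi(Y/R)$, and define $F\in C^\infty(Z;\cK)$ by
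\[
F(x)(Y):=\chi_R(Y)\,v(xe^{\sqrt hY}).
\]
Below, $o(1)$ refers to the limit $h\to0$ with $R$ fixed, while constants $C$ are independent of both $h$ and $R$.

\begin{lem}\label{l:F}
For fixed $R$ the family $F$ is coherent, $\|F\|=1$, and $|F|^2dx$ converges weakly to $\mu$. For each $X\in\fv$,
\begin{equation}\label{e:DP}
\|(D_X-P_X)F\|\leq C/R+o(1),\qquad\|P_XF\|\leq CR+o(1).
\end{equation}
\end{lem}

\begin{proof}
The first three assertions hold because $F(\cdot)(Y)=\chi_R(Y)\pi(e^{\sqrt hY})v$ with $Y$ bounded. By \eqref{e:shift},
\[
D_XF=\chi_R(Y)\,\pi(e^{\sqrt hY})\big(D_X+\omega(X,Y)\big)v+o(1).
\]
In particular $\|D_XF\|\leq CR+o(1)$. The formula for the differential of the exponential map and the identity $B(H,X)=0$ give
\begin{align*}
\frac1i\partial_X\,\pi(e^{\sqrt hY})v&=\pi(e^{\sqrt hY})\,\frac{\sqrt h}i\Big(X+\frac{\sqrt h}2[X,Y]+O(h)\Big)v\\
&=\pi(e^{\sqrt hY})\Big(D_X+\frac12\omega(X,Y)\Big)v+o(1),
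\end{align*}
where $O(h)$ denotes an element of $\fg$. Thus
\[
(P_X-D_X)F=-i(\partial_X\chi_R)\,\pi(e^{\sqrt hY})v+o(1),
\]
and both bounds follow.
\end{proof}

Suppose that $V$ is admissible and $\fu_V\subset\fv$. The operators $P_X$ with $X\in\bar\fu_V$ commute, and $\omega$ identifies $\fu_V$ with the dual of $\bar\fu_V$. We may therefore write $\cK\simeq L^2(\fu_V;\cK')$ in such a way that
\[
P_X=\omega(X,Q_V),\qquad X\in\bar\fu_V,
\]
where $Q_V$ is multiplication by the variable $q\in\fu_V$. For $\Psi\in C^\infty(Z)$ and $x\in Z$, define the bounded operator on $\cK$
\[
\mathbf A_V(\Psi;x):=\Psi\big(xe^{TV}\exp(c_VQ_V)\big).
\]
The main result of this section is the following. The function $F$ in it is the same for all $V$.

\begin{prop}\label{p:key}
If $V$ is admissible and $\fu_V\subset\fv$, then for each $\Psi\in C^\infty(Z)$,
\[
\limsup_{h\to0}\Big|\int_Z\big\langle\mathbf A_V(\Psi;x)F(x),F(x)\big\rangle_{\cK}\,dx-\int\Psi\,d\mu\Big|\leq\frac{C_\Psi}R.
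\]
\end{prop}

\begin{proof}
Write $F=F(x,q)\in\cK'$ in the above realization of $\cK$, and put
\[
w(x,q):=\one_{|q|\leq R^2}\,F(xe^{-\sqrt hq},q).
\]
Then $w$ is coherent and $\|w\|\leq1$. For $X\in\bar\fu_V$ apply \eqref{e:shift} with $Y=-q$, and then \eqref{e:DP}:
\[
\|D_Xw\|\leq\|(D_X-\omega(X,q))F\|+o(1)=\|(D_X-P_X)F\|+o(1)\leq C/R+o(1).
\]
By Lemma~\ref{l:egorov}, the integrals $\int\Psi(xe^{TV})|w|^2$ and $\int\Psi|w|^2$ differ by at most $C_\Psi/R+o(1)$.

By the second bound in \eqref{e:DP}, the mass of $F$ on $\{|q|>R^2\}$ is at most $C/R^2+o(1)$. Since $\Psi$ is uniformly continuous, it follows that
\[
\int\Psi|w|^2=\int\Psi\,d\mu+O_\Psi(R^{-2})+o(1).
\]
In the other integral we change variables $x\mapsto xe^{\sqrt hq}$. Note that
\[
e^{\sqrt hq}e^{TV}=e^{TV}\exp\big(\sqrt h\Ad(e^{-TV})q\big),\qquad\sqrt h\Ad(e^{-TV})|_{\fu_V}\to c_V.
\]
Using uniform continuity again, we get
\[
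\int\Psi(xe^{TV})|w|^2=\int_Z\int_{|q|\leq R^2}\Psi\big(xe^{TV}\exp(c_Vq)\big)|F(x,q)|^2\,dq\,dx+o(1).
\]
Removing the restriction on $q$ costs $O_\Psi(R^{-2})+o(1)$.
\end{proof}

\section{Reduction to uncertainty principles}\label{s:reduction}

Let $\cF$ be the unitary Fourier transform on $\R^k$, with kernel $e^{-2\pi iy\cdot\eta}$. After a dilation, Cohen's FUP gives the following statement.

\begin{prop}[{\cite[Theorem 1.1]{Co}}]\label{p:cohen}
For each $k$ and $\nu>0$ there are $C,\gamma>0$ with the following property. If $L\geq1$ and the Borel sets $S_1,S_2\subset[-L,L]^k$ are $\nu$-porous on lines from scales $1/L$ to $L$, then
\[
\|\one_{S_2}\cF\one_{S_1}\|_{L^2\to L^2}\leq CL^{-\gamma}.
\]
\end{prop}

We need a qualitative version for unbounded sets, in the spirit of \cite[Proposition 2.9]{DJN}, and its elementary counterpart for thin sets.

\begin{lem}\label{l:up}
Fix $k$ and $\nu,C_1,\varepsilon>0$, and let $L$ be large enough. Suppose that the Borel sets $S_1,S_2\subset\R^k$ are
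\begin{enumerate}[i)]
\item both $\nu$-porous on lines from scales $C_1/L$ to $L/C_1$, or
\item both $(L,C_1)$-thin.
\end{enumerate}
Then $\|\one_{S_2}\cF\one_{S_1}\|_{L^2\to L^2}\leq\varepsilon$.
\end{lem}

\begin{proof}
Take $\zeta\in C_c^\infty(B(0,1))$ of $L^2$ norm one, and put $\zeta_y=L^{-k/2}\zeta((\cdot-y)/L)$. The map sending $f$ to the family
\[
f_{y,\eta}:=\cF^{-1}\zeta_\eta\cF\zeta_yf,\qquad y,\eta\in\R^k,
\]
is an isometry into $L^2(dy\,d\eta;L^2(\R^k))$. By Plancherel's theorem in $y$,
\[
\int|\cF(\zeta_yf)|^2\,dy=\big(L^k|\cF\zeta(L\,\cdot)|^2\big)*|\cF f|^2.
\]
The same identity holds with $\cF^{-1}$ in place of $\cF$. Choose $C_2$ so that $\cF\zeta$ has norm at most $\varepsilon/3$ outside $B(0,C_2)$, and let $S_i'=S_i+B(0,C_2/L)$.

Let $f,g$ be unit vectors with $f$ supported in $S_1$ and $\cF g$ supported in $S_2$. By the two identities, up to errors of total norm $\varepsilon/3$ each, $f_{y,\eta}$ is supported in $S_1'\cap B(y,2L)$ and $\cF g_{y,\eta}$ is supported in $S_2'\cap B(\eta,2L)$. Hence
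\[
|\langle f,g\rangle|\leq\frac{2\varepsilon}3+\sup_{y,\eta}\|\one_{S_2'\cap B(\eta,2L)}\cF\one_{S_1'\cap B(y,2L)}\|.
\]
It remains to show that the supremum tends to zero as $L\to\infty$.

In case i), the $S_i'$ are $\nu/2$-porous on lines from scales $1/L'$ to $L'$, where $L'=L/C_3$ for a constant $C_3$. Cover the two balls by boundedly many cubes of side $L'$, and apply Proposition~\ref{p:cohen} to each pair of cubes after translating them.

In case ii), both sets have measure $O(L^{1/2-k})$. The Hilbert--Schmidt norm of the operator is therefore $O(L^{1/2-k})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:control}]
1. Suppose that \eqref{e:main} fails. Then there is a sequence of pairs $(\lambda,u)$ with $\|u\|=1$ along which both terms on the right side tend to zero. If $\lambda$ were bounded along a subsequence, a limit of the $u$ would be an eigenfunction vanishing on $\Omega$. This is impossible by analyticity. So $h=1/\lambda\to0$, and
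\[
\|(h^2\Delta+1)u\|\leq\varepsilon_h^2\,h/\log(1/h)\quad\text{for some positive }\varepsilon_h\to0.
\]
Project $u$ to the spectral window $|h^2\Delta+1|\leq\varepsilon_hh/\log(1/h)$ and normalize. This changes $u$ by $o(1)$ in $L^2$, so we still have $\|u\|_{L^2(\Omega)}\to0$.

Let $\cV$ be the kernel in $C^\infty(Z)$ of $\prod_\sigma(\mathcal C-\sigma)$, where $\sigma$ runs over the distinct eigenvalues of $\Delta$ in this window. It is an orthogonal sum of eigenspaces of $\mathcal C$, so
\begin{equation}\label{e:window}
\|(h^2\mathcal C+1)w\|\leq\frac{\varepsilon_hh}{\log(1/h)}\|w\|,\qquad w\in\cV.
\end{equation}

2. Let $\phi$ be given by Lemma~\ref{l:porous}. Apply Lemma~\ref{l:lift} with $J=2$ and $\delta=\int\phi|u|^2+\sqrt h$, which tends to zero. We obtain a bounded family $H\in\fa$ and unit vectors $v\in\cV$ with $\|v\|_H=O(1)$ and $\int\phi|v|^2\to0$. Since $-h^2\mathcal Cv=|H|^2v+O(\sqrt h)$, we have $|H|\to1$.

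Along a subsequence we are in the setting of Section~\ref{s:micro}, with $\int\phi\,d\mu=0$. By \eqref{e:window}, both $H$ and $-H$ are admissible, with $p(\xi)=\pm\frac12B(\xi,\xi)$. Their fast roots do not vanish at $H_0$, so $\fu_{\pm H}\subset\fv$.

Let $a=\exp(H_0/\beta(H_0))$ and $\Psi(x)=\sum_{|j|\leq\ell}\phi(xa^j)$. By \eqref{e:inv}, $\int\Psi\,d\mu=0$.

3. For $x\in Z$ put
\[
S_\pm(x):=\{q\in\fu_{\pm H}:\Psi(xe^{\pm TH}\exp(c_{\pm H}q))\leq1/2\},\qquad\Pi_\pm(x):=\one_{S_\pm(x)}(Q_{\pm H}).
\]
The form $\omega$ is nondegenerate on $\fu_H\oplus\fu_{-H}$. By \eqref{e:ccr} we may identify $\cK$ with $L^2(\R^k)\otimes\cK'$ so that $Q_H$ and $Q_{-H}$ are invertible linear images of the position and the frequency variable. This identification does not depend on $h,x,\ell$ or $R$.

Apply Lemma~\ref{l:porous} to the fast pairs $(a^{\pm1},\fu_{\pm H})$, and then Lemma~\ref{l:up} i) with $L=e^\ell$. We can thus fix $\ell$ so that $\|\Pi_-(x)\Pi_+(x)\|\leq1/2$ for all $h$ and $x$. For every $f\in\cK$ this gives
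\[
\tfrac12\|f\|\leq\|(1-\Pi_+(x))f\|+\|(1-\Pi_-(x))f\|.
\]
Since $1-\Pi_\pm(x)\leq2\mathbf A_{\pm H}(\Psi;x)$, we conclude that
\[
\mathbf A_H(\Psi;x)+\mathbf A_{-H}(\Psi;x)\geq\tfrac1{16}.
\]
Pair with $F(x)$, integrate over $Z$, and let $h\to0$. Proposition~\ref{p:key} gives $1/16\leq2C_\Psi/R$, which is false for large $R$. This proves \eqref{e:main}.

4. It follows that for all real $\tau$,
\[
\|u\|\leq C\|u\|_{L^2(\Omega)}+m(\tau)\|(\Delta+\tau)u\|,
\]
where $m$ is bounded and $m(\tau)\to0$ as $|\tau|\to\infty$. Indeed, bounded $\tau$ are handled as in step 1, and the case $\tau\leq-1$ is immediate. For a self-adjoint generator and a bounded observation operator, a resolvent estimate of this form implies observability in every positive time; see \cite[Section 2]{Mi} and \cite{BZ}. This is \eqref{e:obs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:que}]
1. We may assume that $\phi$ is smooth and that the lower limit is a limit. Put $h=1/|\lambda_j|$ and $u=u_j$. Let $\cV\subset C^\infty(Z)$ be the joint eigenspace of $\mathcal Z$ containing $u$. Fix $\delta>0$ and apply Lemma~\ref{l:lift} with $J=n$. Along a subsequence we obtain $H\to H_0$ and a limit measure $\mu$ with
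\[
\int\phi\,d\mu\leq\lim\int\phi|u_j|^2+C\delta.
\]
Since $\delta$ is arbitrary, it suffices to prove that $\mu\geq(1-1/N)\,dx$.

Let $p$ be an invariant polynomial of degree at most $n$. By the Harish-Chandra homomorphism, $\Op_h(p)$ acts on $\cV$ by the scalar $p(h\lambda_j)+O(h)$. On the other hand, $\Op_h(p)v=p(H)v+O(\sqrt h)$. We apply this to the Killing forms of the factors in case (A), and to $\tr\xi^m$, $2\leq m\leq n$, in case (B). These polynomials separate Weyl group orbits. So $H_0$ is conjugate to a limit point of $h\lambda_j$, and is therefore regular.

At a regular point of $\fa$ the gradients of these polynomials form a basis of $\fa$; in case (B) this is a Vandermonde determinant. Hence every constant $V\in\fa\setminus0$ is admissible. Also, $\fv$ contains all the root spaces.

By \eqref{e:inv}, $\mu$ is $A$-invariant. Proposition~\ref{p:rigid} and the ergodic decomposition give
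\[
\mu=(1-\kappa)\,dx+\mu_0,\qquad\mu_0(Z)=\kappa,
\]
where $\mu_0$ is $A$-invariant and has zero entropy for every element of $A$. We must show that $\kappa\leq1/N$.

2. We choose a set $\mathcal W\subset\fa$ of $N$ directions. In case (A), it consists of the $V$ at which each of the $n$ positive roots takes one of the values $\pm1$. In case (B), it consists of the traceless parts of the matrices $\operatorname{diag}(\one_I)$, where $I\subset\{1,\ldots,n\}$ has $\lfloor n/2\rfloor$ elements.

For $V\in\mathcal W$ we have $\beta(V)=1$. The fast roots are those with $\alpha(V)=1$, and $c_V$ is the identity. The property we need is that
\begin{equation}\label{e:opposite}
\Sigma(V,V'):=\{\alpha\in\Sigma:\alpha(V)=1,\ \alpha(V')=-1\}\neq\varnothing
\end{equation}
for distinct $V,V'\in\mathcal W$. This is clear in case (A). In case (B), take the root $e_i-e_{i'}$ with $i\in I\setminus I'$ and $i'\in I'\setminus I$.

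Fix $\varepsilon>0$ and a large $\ell$. Lemma~\ref{l:thin}, applied to $(\exp V,\fu_V)$, gives functions $\Psi_V$ with $\int\Psi_V\,d\mu\geq\kappa-\varepsilon$ such that the sets
\[
S_V(x):=\{q\in\fu_V:\Psi_V(xe^{TV}\exp q)>0\}
\]
are $(e^\ell,C)$-thin. The projections $\Pi_V(x):=\one_{S_V(x)}(Q_V)$ satisfy $\mathbf A_V(\Psi_V;x)\leq\Pi_V(x)$.

3. We claim that for large $\ell$, uniformly in $h$ and $x$,
\begin{equation}\label{e:orth}
\|\Pi_V(x)\Pi_{V'}(x)\|\leq\varepsilon\quad\text{for distinct }V,V'\in\mathcal W.
\end{equation}
The root spaces are one-dimensional. Write $P_\alpha$ for the operator \eqref{e:ccr} attached to a basis vector of $\fg_\alpha$. Then $P_\alpha$ and $P_\gamma$ commute unless $\gamma=-\alpha$. The projection $\Pi_V(x)$ is a function of the $P_\alpha$ with $\alpha(V)=1$, and likewise for $V'$.

The set
\[
\{\alpha:\alpha(V)=1\}\cup\{\alpha:\alpha(V')=1,\ \alpha(V)\neq-1\}
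\]
contains no pair of opposite roots. So there is a Schr\"odinger model in which the corresponding $P_\alpha$ are coordinates $(y,y')$, with $y\in\R^k$ indexed by $\Sigma(V,V')$. By \eqref{e:opposite}, $k\geq1$. The remaining operators which enter $\Pi_{V'}(x)$ are the $P_{-\alpha}$ with $\alpha\in\Sigma(V,V')$. They are nonzero multiples of the frequencies dual to $y$.

Both projections therefore act fiberwise in $y'$. On each fiber they have the form $\one_{S_1}$ and $\cF^{-1}\one_{S_2}\cF$, where $S_1,S_2\subset\R^k$ are fixed linear images of affine slices of $S_V(x)$ and $S_{V'}(x)$. These sets are $(e^\ell,C')$-thin, so \eqref{e:orth} follows from Lemma~\ref{l:up} ii).

4. The norm of $\sum_V\Pi_V(x)$ equals the norm of the block matrix $(\Pi_V(x)\Pi_{V'}(x))_{V,V'}$ on $\cK^N$. By \eqref{e:orth}, this is at most $1+N\varepsilon$. Hence
\[
\sum_{V\in\mathcal W}\mathbf A_V(\Psi_V;x)\leq1+N\varepsilon.
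\]
Pair with $F(x)$ and integrate over $Z$. Letting $h\to0$ and then $R\to\infty$ in Proposition~\ref{p:key}, we obtain $N(\kappa-\varepsilon)\leq1+N\varepsilon$. Since $\varepsilon$ is arbitrary, $\kappa\leq1/N$.
\end{proof}

\end{document}
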